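\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\qed\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\qed\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[The Kupka--Smale property for parabolic systems]
{Genericity of the Kupka--Smale property for parabolic equations and reaction--diffusion systems}
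\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The generic dynamics of semilinear parabolic equations and systems on a bounded domain of any dimension is investigated. We prove that, after a generic perturbation of the reaction term alone, all equilibria and periodic orbits are hyperbolic and all connecting orbits are transverse. Floquet multipliers are moved off the unit circle by a parabolic blow-up at a zero of an adjoint solution. The scalar case settles the Kupka--Smale problem left open by Brunovsk\'y, Joly and Raugel.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper concerns the generic dynamics of parabolic systems of the form
\begin{equation}\label{prob}
u_t=D\Delta u+f(x,u,\nabla u),\qquad x\in\Omega,
\end{equation}
with homogeneous Dirichlet or Neumann boundary conditions. Here $\Omega\subset\R^N$, $N\geq1$, is a bounded connected open set of class $C^2$, $u$ takes values in $\R^m$, $m\geq 1$, and $D={\rm diag}(d_1,\dots,d_m)$ with $d_i>0$.

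By the theorem of Kupka \cite{Ku} and Smale \cite{Sm1}, the equilibria and periodic orbits of a generic vector field are hyperbolic, and their stable and unstable manifolds meet transversally. The proof uses perturbations supported near a point of the phase space. Such perturbations are not available for \eqref{prob}, since $f$ sees only the values of $u$ and $\nabla u$ at one point $x$. Whether the theorem nevertheless holds for scalar equations in dimension $N\geq2$ was asked by Joly and Raugel \cite{JR3}. Brunovsk\'y, Joly and Raugel \cite{BJR} proved the transversality part and left open the generic hyperbolicity of periodic orbits.

We answer this question affirmatively. Our proof covers systems, and it needs only perturbations that do not depend on $\nabla u$.

Fix $q>N+2$. If $I$ is an interval or $\T=\R/\mathbb Z$, we set $Y(I)=L^q(\Omega\times I;\R^m)$. We denote by $W(I)$ the space of functions with $u,\nabla u,\nabla^2u,u_t\in L^q(\Omega\times I)$ which satisfy the boundary condition. Their time traces form a Banach space $X\subset C^1(\overline\Omega;\R^m)$, on which \eqref{prob} generates a local semiflow. By parabolic smoothing, the following notions are unchanged if $X$ is replaced by a fractional power space contained in $C^1$, as in \cite{BJR,He1}.

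\begin{Definition}\label{def}
An equilibrium is \emph{hyperbolic} if the linearized operator has no spectrum on the imaginary axis. A nonconstant periodic solution is \emph{hyperbolic} if the derivative of the period map has exactly one eigenvalue on the unit circle, counted with algebraic multiplicity.

A \emph{connecting orbit} is a solution defined for all $t\in\R$, neither stationary nor periodic, which approaches a hyperbolic equilibrium or periodic orbit as $t\to-\infty$, and one (possibly the same) as $t\to+\infty$. It is \emph{transverse} if $T^u+T^s=X$. Here $T^u$ and $T^s$ consist of the values at $t=0$ of the solutions of the linearized equation which are bounded on $(-\infty,0]$ and on $[0,+\infty)$ respectively. They are the tangent spaces to the unstable and stable manifolds.

We say that $f$ is \emph{Kupka--Smale} if all equilibria and periodic orbits of \eqref{prob} are hyperbolic and all connecting orbits are transverse.
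\end{Definition}

Spaces of $C^r$ functions carry the Whitney topology. Its basic neighborhoods of $0$ are defined by $|\p^\alpha g|<\e$ for $|\alpha|\leq k$, where $k\leq r$ is finite and $\e$ is a positive continuous function.

\begin{Theorem}\label{main}
Let $F\in C^\infty(\overline\Omega\times\R^m\times\R^{mN};\R^m)$ and $2\leq r\leq\infty$. The set of $g\in C^r(\overline\Omega\times\R^m;\R^m)$ for which
$$
f(x,u,\nabla u)=F(x,u,\nabla u)+g(x,u)
$$
is Kupka--Smale is a dense $G_\delta$.
\end{Theorem}

For $F=0$, the theorem says that a generic reaction--diffusion system $u_t=D\Delta u+g(x,u)$ is Kupka--Smale. The problem of \cite{BJR,JR3} is the case $m=1$ of the following consequence.

\begin{Corollary}\label{cor}
Let $2\leq r\leq\infty$. The Kupka--Smale nonlinearities form a dense $G_\delta$ in $C^r(\overline\Omega\times\R^m\times\R^{mN};\R^m)$. In particular, all periodic orbits of \eqref{prob} are hyperbolic for generic $f$.
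\end{Corollary}

Our proof of hyperbolicity uses a parabolic blow-up like the one by which Felli and Primo \cite{FP} describe solutions of heat equations at the pole of a Hardy potential. There, the monotonicity of the parabolic Almgren frequency, due to Poon \cite{Po}, excludes vanishing of infinite order, and a blow-up along $(\lambda x,\lambda^2t)$ then yields a nontrivial self-similar profile; see also Chen \cite{Ch}. We show that, if a nontrivial Floquet multiplier stays on the unit circle under all perturbations, then a certain nonzero adjoint solution must vanish at a given point under all perturbations. We then perturb at parabolic distance $\lambda$ from that point. In the blow-up limit, the product of the profile with the heat kernel has to satisfy a differential equation, which it cannot. When the $d_i$ are not all equal, no Gaussian weight suits all the components. We then replace the monotonicity formula with a Carleman estimate, which gives a profile at most points.

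The restriction to perturbations $g(x,u)$ causes a second difficulty. Such a perturbation acts at every time at which $u(x,\cdot)$ returns to a given value, so that first variations may cancel. We use perturbations which, along the solution, oscillate at the parabolic scale near one point and much faster in space near all its returns. Diffusion damps the latter oscillations, and the second variation sees only the chosen point.

Several cases were known before. For scalar equations on an interval, transversality is automatic \cite{An,He2}. On the circle, generic hyperbolicity and the generic Morse--Smale property were proved in \cite{JR1,JR2}, using \cite{CR}. These results rely on the zero number. For scalar equations with $f=f(x,u)$, which have no periodic orbits, the Morse--Smale property is generic in every dimension \cite{BP}. The closest result to ours is \cite{BJR}, where $m=1$ and transversality is obtained by perturbations depending on $\nabla u$. To our knowledge, generic hyperbolicity of periodic orbits had not been proved for scalar equations with $N\geq2$ or for reaction--diffusion systems.

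We borrow three further devices. The use of rapidly oscillating functions to show that an obstruction to transversality has infinite rank is due to Henry \cite{He3}. Removing a first order obstruction by a second variation is in the spirit of Wendl's treatment of Petri's condition \cite{We}. The use of a Banach space of smooth perturbations follows Floer \cite{Fl}.

Section \ref{sec:freq} deals with the frequency function and local profiles. Section \ref{sec:osc} constructs the oscillating perturbations, which are used in Section \ref{sec:trans} to obtain nondegeneracy and transversality. Section \ref{sec:blow} contains the blow-up argument and the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\medskip\noindent
{\bf Notation.} The following conventions are in force throughout.
\begin{itemize}
\item[-] Until the final proofs $f$ is $C^\infty$, so solutions are smooth in the interior. We use freely the $L^q$ theory and the interior estimates for linear parabolic systems \cite{Fr,LSU}.
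\item[-] $\nabla$ acts on $x$ only. The second argument of a reaction term is denoted by $y\in\R^m$.
\item[-] $f',f'',f'''$ are the derivatives of the map $u\mapsto f(\cdot,u,\nabla u)$ at the solution under consideration.
\item[-] A dot denotes $\frac d{d\e}\big|_{\e=0}$ when $f$ is replaced by $f+\e h$, with $h=h(x,y)$.
\item[-] $\lambda$ is a parameter tending to $0^+$.
\end{itemize}

\section{The parabolic frequency function and local profiles}\label{sec:freq}

Let $I$ be an open interval and $\kappa\in\R\setminus\{0\}$. We consider smooth functions $v:\Omega\times I\to\R^m$ which satisfy, on every compact set and for some $C$,
\begin{equation}\label{ineq}
|\kappa v_t-D\Delta v|\leq C(|v|+|\nabla v|).
\end{equation}
We say that $v$ has a \emph{profile} at $z_0=(x_0,t_0)$ if there are $d\in\N$ and a nonzero polynomial $P$ such that
\begin{equation}\label{profile}
\lambda^{-d}v(x_0+\lambda x,t_0+\lambda^2t)\to P(x,t)\quad\text{locally uniformly}.
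\end{equation}
By Taylor's formula, this fails exactly when $v$ is flat at $z_0$, that is, when $v$ and all its derivatives vanish there. The next lemma is known in essence, see \cite{Ch,EF,FP,Po}. We prove the local form that we need.

\begin{Lemma}\label{l:freq}
Let $d_1=\dots=d_m$. If $v$ satisfies \eqref{ineq} and $v(\cdot,t_0)\not\equiv0$, then $v$ has a profile at every point of $\Omega\times\{t_0\}$.
\end{Lemma}

\begin{pf}
The set of $x_0$ such that $v$ is flat at $(x_0,t_0)$ is closed in $\Omega$, so it suffices to show that it is open. After a translation and a linear change of time, $v$ is flat at the origin and $|v_t+\Delta v|\leq C(|v|+|\nabla v|)$ in $B_{2\rho}\times[0,T]$. Let $w=\eta v$, where $\eta\in C_c^\infty(B_{2\rho})$ equals $1$ on $B_\rho$. With norms and scalar products taken in $L^2(t^{-N/2}e^{-|x|^2/4t}dx)$, set
$$
H(t)=\|w\|^2,\qquad E(t)=t\|\nabla w\|^2,\qquad \cN(t)=E(t)/H(t).
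$$
Let $Aw=-\Delta w+\frac x{2t}\cdot\nabla w$ and $R=w_t+\Delta w$. In the variable $x/\sqrt t$ one finds
$$
E=t\langle Aw,w\rangle,\qquad H'=2\langle Aw+R,w\rangle,\qquad E'=2t\langle Aw+R,Aw\rangle .
$$
Hence, where $H>0$, Schwarz's inequality gives
$$
\cN'\geq\frac{2t}{H^2}\Big(\|Aw+\tfrac12R\|^2H-\langle Aw+\tfrac12R,w\rangle^2\Big)-\frac{t\|R\|^2}{2H}\geq-\frac{t\|R\|^2}{2H}.
$$
Moreover $\|R\|^2\leq C(H+E/t+e^{-b/t})$ with $b=\rho^2/8$. So on any interval where $H>e^{-b/t}$ we have $\cN'\geq-C(\cN+1)$ and $|tH'/H-2\cN|\leq C\sqrt t\,(\cN+1)$. We take $T\leq b/24$ so small that, on such intervals,
\begin{equation}\label{mono}
\cN-1\leq \frac{tH'}H\leq3(\cN+1),\qquad \cN(t)+1\leq2(\cN(t')+1)\quad\text{for }t\leq t'.
\end{equation}

Suppose that $He^{b/(12t)}$ is unbounded on $(0,T]$. Maximizing it over $[t_*,T]$ for a suitable $t_*$, we find $t_1<T$ at which it exceeds $1$ and has nonpositive derivative. By \eqref{mono},
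$$
\cN(t_1)+1\leq \frac b{12t_1}+2\leq \frac b{6t_1}.
$$
On the maximal interval $(t_2,t_1]$ where $H>e^{-b/t}$, we deduce that $tH'/H\leq b/t_1\leq b/t$. Thus $He^{b/t}$ is nonincreasing there, which forces $t_2=0$. It follows that $H(t)\geq H(t_1)(t/t_1)^{b/t_1}$ for $t\leq t_1$. This is impossible, because flatness gives $H(t)=O(t^k)$ for every $k$.

Therefore $H\leq Ce^{-b/(12t)}$, and $\int_{B_r}|v(x,t)|^2dx\leq Ce^{-b/(24t)}$ for $r^2=b/6$. Since $v$ is smooth, it is flat at every point of $B_r\times\{0\}$.
\end{pf}

\begin{Proposition}\label{p:profile}
Let $d_1,\dots,d_m>0$ be arbitrary.
\begin{itemize}
\item[(i)] A solution of \eqref{ineq} which vanishes on a nonempty open set $B\times J$ vanishes on $\Omega\times J$.
\item[(ii)] Let $\cV$ be a finite dimensional space of solutions of \eqref{ineq}, on which $v\mapsto v(\cdot,t)$ is injective for a dense set of $t$. Then the points at which every $v\in\cV\setminus\{0\}$ has a profile form an open dense set.
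\end{itemize}
\end{Proposition}

\begin{pf}
Let $\cV^k_z$ be the space of those $v\in\cV$ whose derivatives of order at most $k$ vanish at $z$. The set in (ii) is $\{z:\cV_z^k=0\text{ for some }k\}$, which is open. If the $d_i$ are equal, both statements now follow from Lemma \ref{l:freq}.

In general, (i) is the unique continuation theorem of Saut and Scheurer \cite{SS}. It is derived from a Carleman estimate for $\kappa\p_t-d_i\Delta$ which absorbs the terms of order at most one. The weight can be taken the same for all $i$, and the estimates for the components can be added.

For (ii), given a nonempty open set, choose $z$ in it and $k\in\N$ so as to minimize $\dim\cV^k_z$. For $z'$ near $z$, the spaces $\cV^k_{z'}=\cV^{k+1}_{z'}$ have constant dimension and form a smooth bundle. If $z'\mapsto v_{z'}$ is a section, differentiating the identities $(\p^\alpha v_{z'})(z')=0$, $|\alpha|\leq k$, shows that its derivatives are sections as well. So $\cV^k_{z'}$ does not depend on $z'$. Its elements vanish near $z$, and by (i) they are zero.
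\end{pf}

\begin{Corollary}\label{c:uc}
Let $v$ be smooth in $\Omega\times I$, belong to $W(J)$ for every compact interval $J\subset I$, and satisfy \eqref{ineq} with $\kappa>0$ and a uniform constant. If $v$ vanishes on a nonempty open set, then $v\equiv0$.
\end{Corollary}

\begin{pf}
By Proposition \ref{p:profile}, $v(\cdot,t)=0$ for some $t$. Forward uniqueness and backward uniqueness \cite{BT} give the conclusion.
\end{pf}

\section{Returns of an orbit and oscillating perturbations}\label{sec:osc}

In this section $u$ is either a nonconstant periodic solution, with time taken modulo the minimal period, or a connecting orbit with limiting solutions $p^-$ and $p^+$. We set $\mathcal S=\{u\}$ or $\mathcal S=\{u,p^-,p^+\}$ accordingly. By backward uniqueness, $t\mapsto u(\cdot,t)$ is injective and does not meet the orbits of $p^\pm$. On compact subsets of $\Omega$, all derivatives of $u$ are bounded uniformly in time.

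A \emph{return} of $z_0=(x_0,t_0)$ is a pair $(w,t')$ with $w\in\mathcal S$, $w(x_0,t')=u(z_0)$ and $w(\cdot,t')\neq u(\cdot,t_0)$. We call $z_0$ \emph{good} if $u_t(z_0)\neq0$ and, for every return,
\begin{equation}\label{good}
w_t(x_0,t')\neq0,\qquad \nabla w(x_0,t')-\nabla u(z_0)\neq0 .
\end{equation}
For $m=1$, a statement close to the next lemma is proved in \cite{BJR} by means of singular nodal sets.

\begin{Lemma}\label{l:good}
Good points are dense.
\end{Lemma}

\begin{pf}
By Corollary \ref{c:uc}, every nonempty open set contains a nonempty open set $U$ on which some component $u^i_t$ does not vanish. Fix $w\in\mathcal S$. Consider the points $(x,t)\in U$ such that $u^i(x,t)$ is a critical value of $w^i(x,\cdot)$. They form an $F_\sigma$ set, which is null by the theorems of Sard and Fubini, and hence meagre.

The set of $(x,t,t')$ with $(x,t)\in U$ and
$$
w^i(x,t')=u^i(x,t),\qquad w^i_t(x,t')\neq0,\qquad w(\cdot,t')\neq u(\cdot,t)
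$$
is a countable union of smooth graphs $t'=\tau(x,t)$ over open sets. By Baire's theorem, it suffices to show that for no such graph can $(w,\nabla w)(x,\tau(x,t))=(u,\nabla u)(x,t)$ hold on an open box.

If it did, differentiating $w(x,\tau)=u$ in $x$ would give $\nabla\tau=0$. Then $w(\cdot,\tau(t))=u(\cdot,t)$ on an open subset of $\Omega$, and \eqref{prob} gives $w_t=u_t=\tau'w_t$ there. So $\tau=t+s$ for a constant $s$. Corollary \ref{c:uc} yields $w(\cdot,t+s)=u(\cdot,t)$, a contradiction.
\end{pf}

It will be convenient to change the time variable, so that
\begin{equation}\label{kappa}
\kappa(t)u_t=D\Delta u+f(x,u,\nabla u),
\end{equation}
where $\kappa$ is smooth, positive, and constant near $\pm\infty$ (constant in the periodic case). The linearized operator is
$$
L=\kappa\p_t-D\Delta-f',\qquad\text{and}\quad L(\kappa u_t)=0 .
$$

Let $z_0$ be good and $y_0=u(z_0)$. By \eqref{good}, $z_0$ has at most countably many returns. Hence the vectors of $\R^m$ whose products with $u_t(z_0)$ and with all the quantities in \eqref{good} are nonzero form a dense set. We call them \emph{admissible}. Given an affine map $\ell:\R^N\to\R^m$ with $\ell(x_0)$ admissible, we define a smooth function $\theta$ near $(x_0,y_0)$ by
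$$
\ell(x)\cdot u\big(x,\theta(x,y)\big)=\ell(x)\cdot y,\qquad\theta(x_0,y_0)=t_0,
$$
and we set $\vartheta(x,t)=\theta(x,u(x,t))$.

\begin{Lemma}\label{l:phase}
Let $O$ be a sufficiently small open neighborhood of $(x_0,y_0)$. Then $\{(x,t):(x,u(x,t))\in O\}$ is the disjoint union of two open sets $U_0$ and $U_1$, where $U_0$ shrinks to $z_0$ as $O$ shrinks, and
$$
\vartheta=t,\quad\theta_y=\frac{\ell}{\ell\cdot u_t}\quad\text{on }U_0,
\qquad |\nabla\vartheta|,\,|\vartheta_t|\geq c>0\quad\text{on }U_1 .
$$
The last bounds also hold for $\theta(x,p^\pm)$ wherever $(x,p^\pm)\in O$.
\end{Lemma}

\begin{pf}
Let $U_0$ be the part where $t$ lies in a fixed short interval around $t_0$. The statements on $U_0$ follow from the implicit function theorem. At a return $(w,t')$, the function $\theta(x,w(x,t))$ has spatial gradient and time derivative
$$
\frac{\ell(x_0)\cdot(\nabla w(x_0,t')-\nabla u(z_0))}{\ell(x_0)\cdot u_t(z_0)}\neq0,
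\qquad
\frac{\ell(x_0)\cdot w_t(x_0,t')}{\ell(x_0)\cdot u_t(z_0)}\neq0 .
$$
The union of the orbits in $\mathcal S$, with the short arc around $u(\cdot,t_0)$ removed, is compact in $C^\infty_{\rm loc}(\Omega)$. This gives the uniform bounds for small $O$.
\end{pf}

For $e\in\R^N$ we introduce the phase
$$
S(x,y)=\frac{\theta(x,y)}{\lambda^2}+\frac{e\cdot x}{\lambda}.
$$
Functions of $(x,y)$ are evaluated at $y=u(x,t)$ when no argument is shown. An \emph{amplitude} is a smooth $\mathbb C^m$-valued function of $(x,t)$, possibly depending on $\lambda$, supported where $(x,u)$ lies in a fixed compact subset of $O$. For amplitudes, $O(\lambda^j)$ refers to the function and to all its derivatives.

\begin{Lemma}\label{l:wkb}
For every $M$ there are differential operators $T_+$ and $T_-=\overline{T_+}$, depending on $\lambda$, such that for every amplitude $b=O(1)$
$$
L(e^{\pm iS}T_\pm b)=e^{\pm iS}\big(b+O(\lambda^M)\big).
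$$
On $U_1$ we have $T_\pm b=O(\lambda^4)$. On $U_0$ we have
\begin{equation}\label{T}
T_+b=\lambda^2\sigma^{-1}b+i\lambda^3\sigma^{-1}(2D\p_e+Z)\sigma^{-1}b+O(\lambda^4),
\qquad\sigma=i\kappa+|e|^2D,
\end{equation}
where $\p_e=e\cdot\nabla$ and $Z$ is a smooth matrix function, linear in $e$.
\end{Lemma}

\begin{pf}
On $U_0$,
$$
e^{-iS}Le^{iS}=\lambda^{-2}\big(\sigma-i\lambda(2D\p_e+Z)+\lambda^2L\big),
$$
where $Z$ comes from the first order part of $f'$. On $U_1$,
$$
e^{-iS}Le^{iS}=\lambda^{-4}\big(|\nabla\vartheta|^2D+\lambda R_\lambda\big),
$$
where $R_\lambda$ is a differential operator whose coefficients are bounded with all their derivatives. The matrices $\sigma$ and $|\nabla\vartheta|^2D$ are uniformly invertible. We take for $T_+$ a sufficiently long partial sum of the Neumann series.
\end{pf}

\begin{Lemma}\label{l:rank}
Let $\psi(x,t)\not\equiv0$ be integrable and smooth in the interior. There is $I_0\neq0$ such that, for every $k$, there exist smooth functions $h(x,y)$ and $V(x,t)$, depending on $\lambda$ and linearly on $c\in\R^k$, with the following properties, uniformly for $|c|=1$:
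\begin{itemize}
\item[(i)] $V=0$ near $\p\Omega$, and in the uniform norm
$$
LV-h=O(\lambda^4),\quad |V|+|\nabla V|=O(\lambda^2),\quad V_t=O(1),\quad h_y=O(\lambda^{-2});
$$
\item[(ii)] $-2\iint\psi\cdot h_yV\to I_0$;
\item[(iii)] if $p^\pm$ is periodic, the integral over one period of $h(x,p^\pm)$ against a fixed periodic function, smooth in the interior, is $O(\lambda^4)$.
\end{itemize}
\end{Lemma}

\begin{pf}
Choose a good point $z_0$ with $\psi(z_0)\neq0$, a function $\theta$ as above, and $a_0\in\R^m$ with $(\psi\cdot a_0)(\theta_y\cdot a_0)\neq0$ at $z_0$. Let $a=\eta a_0$, where $\eta\in C_c^\infty(O)$ and $\eta(x_0,y_0)=1$. If $O$ is small, then
$$
I_0:=\iint_{U_0}\kappa^{-1}(\psi\cdot a)(\theta_y\cdot a)\neq0 .
$$
Put $h=a\sum_{j=1}^kc_j\cos(j\theta/\lambda^2)$. Lemma \ref{l:wkb}, applied to each term with $e=0$, gives $V$ satisfying (i). On $U_1$ we have $h_yV=O(\lambda^2)$. On $U_0$,
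$$
h_yV=-\kappa^{-1}(\theta_y\cdot a)\,a\sum_{j,l}c_jc_l\,\frac jl\,\sin\frac{jt}{\lambda^2}\sin\frac{lt}{\lambda^2}+O(\lambda^2).
$$
The last sum converges weakly to $\frac12|c|^2$, which proves (ii). Integration by parts in $t$, allowed by Lemma \ref{l:phase}, proves (iii).
\end{pf}

\section{Nondegeneracy and transversality}\label{sec:trans}

Let $g_1,g_2,\dots\in C_c^\infty(\overline\Omega\times\R^m;\R^m)$ satisfy $\|g_i\|_{C^i}\leq2^{-i}$ and span a dense subspace of $C^\infty$, for the locally uniform convergence of all derivatives. We take $\cG=\ell^2$ as parameter space. A sequence $(c_i)\in\cG$ is denoted by the smooth function $g=\sum c_ig_i$ that it defines, and $f=F+g$.

The following variant of the transversality theorem tolerates a failure of surjectivity.

\begin{Lemma}\label{l:sard}
Let $E,Y$ be separable Banach spaces, and let $\Phi$ be a smooth map from an open subset of $\cG\times E$ to $Y$. Assume that, at every zero of $\Phi$,
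\begin{itemize}
\item[(a)] the partial derivative $\p_E\Phi$ is a Fredholm operator;
\item[(b)] for every $\psi\in Y^*\setminus\{0\}$ annihilating $\ran d\Phi$, the form $\psi\circ d^2\Phi$ has infinite rank on $\ker d\Phi$.
\end{itemize}
Then $0$ is a regular value of $\Phi(g,\cdot)$ for all $g$ outside a meagre set.
\end{Lemma}

\begin{pf}
Let $\Sigma_n$ be the set of zeros at which $\ran d\Phi$ has codimension $n$. By separability, it suffices to treat a neighborhood in $\Sigma_n$ of a point $z\in\Sigma_n$. Write $Y=\ran d\Phi(z)\oplus\R^n$ and $\Phi=(\Phi_1,\Phi_2)$. By (a), near $z$ the set $\mathcal Z=\{\Phi_1=0\}$ is a smooth manifold and the projection $\pi:\mathcal Z\to\cG$ is a Fredholm map. If $n=0$, the Sard--Smale theorem \cite{Sm2} applied to $\pi$ gives the conclusion.

Let $n\geq1$, and let $\omega$ be a component of $\Phi_2|_{\mathcal Z}$. At the points of $\Sigma_n$ near $z$, $d\Phi_2$ vanishes on $\ker d\Phi_1$, so $d\omega=0$. By (b), the Hessian of $\omega$ at $z$ has infinite rank. For any $k$ we can therefore find, in a chart, $k$ directional derivatives of $\omega$ with independent differentials at $z$. Near $z$, their common zeros form a submanifold of $\mathcal Z$ of codimension $k$ which contains $\Sigma_n$. For large $k$, the restriction of $\pi$ to it has negative index, so its image is meagre by the Sard--Smale theorem.
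\end{pf}

\begin{remark}\label{r:smooth}
All derivatives with respect to $g$ used below are found by solving linear problems whose data involve finitely many derivatives of the direction $h$ on a bounded set. They are thus defined and continuous for $h\in C^\infty$, and an identity valid for $h\in\cG$ holds for all smooth $h$. We may also use smooth directions to verify (b). Indeed, those $h$ which occur in elements of $\ker d\Phi$ form a closed subspace of finite codimension of $C^\infty$, in which the elements of $\cG$ are dense.
\end{remark}

After rescaling time, periodic orbits are the zeros of
\begin{equation}\label{per}
\Phi(g,p,\kappa)=\kappa p_t-D\Delta p-f(x,p,\nabla p)\in Y(\T).
\end{equation}
Here $\kappa>0$, and $p$ ranges over the open set of elements of $W(\T)$ with minimal period $1$. The partial derivative $(v,\dot\kappa)\mapsto Lv+\dot\kappa p_t$ is Fredholm of index $1$. We call the orbit \emph{nondegenerate} if this operator is onto. Its kernel is then spanned by $(p_t,0)$.

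\begin{Proposition}\label{p:nondeg}
For all $g\in\cG$ outside a meagre set, every periodic orbit is nondegenerate.
\end{Proposition}

\begin{pf}
We verify (b) for \eqref{per}. A functional $\psi$ as in (b) is a function in $L^{q'}$ with $L^*\psi=0$, so it is smooth in the interior. Take $h$ and $V$ from Lemma \ref{l:rank}. Let $n$ be the codimension of $\ran\p_E\Phi$. For $c$ in a subspace of $\R^k$ of dimension at least $k-n$, the equation $Lv+\dot\kappa p_t=h$ is solvable.

We choose the solution for which $(v-V,\dot\kappa)$ lies in a fixed closed complement of $\ker\p_E\Phi$. It depends linearly on $c$. For $|c|=1$ we have $v-V=O(\lambda^4)$ in $W(\T)$ and $\dot\kappa=O(\lambda^4)$. The value of $\psi\circ d^2\Phi$ on $(h,v,\dot\kappa)\in\ker d\Phi$ is therefore
\begin{equation}\label{hess}
\iint\psi\cdot\big(2\dot\kappa v_t-2h_yv-f''(v,v)\big)=I_0+o(1).
\end{equation}
For small $\lambda$, the form is thus definite on a subspace of dimension at least $k-n$. Since $k$ is arbitrary, (b) holds.
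\end{pf}

Let $p$ be nondegenerate, and fix $\zeta_0\in C_c^\infty(\Omega\times(0,1);\R^m)$ with $\iint p_t\cdot\zeta_0\neq0$. The map
\begin{equation}\label{iso}
(v,\dot\kappa)\mapsto\Big(Lv+\dot\kappa p_t,\ \iint v\cdot\zeta_0\Big)
\end{equation}
is an isomorphism. Keeping $\iint p\cdot\zeta_0$ fixed, we obtain a smooth \emph{branch} $g\mapsto(p_g,\kappa_g)$ on an open set $\cO\subset\cG$, along which \eqref{iso} remains invertible. Translating $\zeta_0$ shows that $p_g(\cdot,\cdot+s)$ is smooth in $(g,s)$. By separability, countably many branches contain all nondegenerate periodic orbits, up to time translation.

The same holds for equilibria with invertible linearization. We regard them as $1$-periodic solutions with $\kappa_g=1$.

\begin{Proposition}\label{p:trans}
For all $g\in\cG$ outside a meagre set, every connecting orbit is transverse.
\end{Proposition}

\begin{pf}
It suffices to consider two hyperbolic branches $(p_g^\pm,\kappa_g^\pm)$, $g\in\cO$. We may assume that, for some $\delta>0$, all their Floquet multipliers $\mu$ other than the trivial one satisfy $|\log|\mu||>3\delta$.

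\smallskip\noindent\emph{Step 1: the functional setting.}
Let $\chi_-+\chi_+=1$ be a smooth partition of unity on $\R$ with $\chi_\pm(t)=1$ for $\pm t\geq1$. Put $\kappa_g(t)=\sum_\pm\chi_\pm(t)\kappa_g^\pm$. Let $W_\beta$ and $Y_\beta$ consist of the functions whose product with $e^{\beta\sqrt{1+t^2}}$ lies in $W(\R)$ and $Y(\R)$ respectively. For $s_\pm\in\R$ and $w\in W_\delta$, set
$$
u=\sum_\pm\chi_\pm\,p^\pm_g(\cdot,\cdot+s_\pm)+w,
\qquad\Phi(g,s_\pm,w)=\kappa_gu_t-D\Delta u-f(x,u,\nabla u).
$$
This is a smooth map into $Y_\delta$. We restrict it to the open set where $u(\cdot,0)$ lies on neither limiting orbit.

Connecting orbits converge with asymptotic phase at the rate $e^{-3\delta|t|}$, see \cite[Chapters 5 and 8]{He1}. Hence the zeros of $\Phi$ are exactly the connecting orbits between the two branches, written in the form \eqref{kappa}. Fix a zero, and absorb $s_\pm$ into $p^\pm$. Then $\p_E\Phi$ is given by the action of $L$ on
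$$
\widetilde W=W_\delta+\R\chi_-p_t^-+\R\chi_+p_t^+ .
$$

Let $L^\pm$ be the linearizations at $p^\pm$. By the Floquet decomposition and the theory of exponential dichotomies \cite[\S\S7.2, 7.6]{He1}, $L^\pm:e^{\beta t}W(\R)\to e^{\beta t}Y(\R)$ is invertible for $0<|\beta|\leq\delta$. Moreover, on their common domain, the inverses for $\beta=\delta$ and $\beta=-\delta$ differ by a multiple of $p^\pm_t$. Patching these inverses gives an inverse of $L$ modulo compact operators. So $L:W_\beta\to Y_\beta$ is Fredholm for $0<|\beta|\leq\delta$, and (a) holds. We also have
\begin{equation}\label{asym}
v\in W_{-\delta}\ \text{ and }\ Lv\in Y_\delta\quad\Longrightarrow\quad v\in\widetilde W .
\end{equation}
Indeed, the coefficients of $L-L^\pm$ are $O(e^{-3\delta|t|})$ as $t\to\pm\infty$. Hence $L^\pm(\chi_\pm v)\in Y_\delta$, and it suffices to compare the two inverses.

\smallskip\noindent\emph{Step 2: verification of (b).}
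By \eqref{asym}, $Y_\delta/L\widetilde W$ embeds into the finite dimensional space $Y_{-\delta}/LW_{-\delta}$. So a functional $\psi$ as in (b) extends to a continuous functional on $Y_{-\delta}$ which annihilates $LW_{-\delta}$. It is thus a nonzero function with $e^{\delta|t|}\psi\in L^{q'}$ and $L^*\psi=0$, and Lemma \ref{l:rank} applies.

As before, for $c$ in a subspace of $\R^k$ of bounded codimension, $h$ is the first component of an element of $\ker d\Phi$. The corresponding first variation $v$ of $u$ is bounded and solves $Lv+\dot\kappa u_t=h$. If $p^\pm$ is nonconstant, we test the equation
$$
L^\pm\dot p^\pm+\dot\kappa^\pm p_t^\pm=h(x,p^\pm)
$$
with the periodic solution of the adjoint problem, which is not orthogonal to $p_t^\pm$ by nondegeneracy. Lemma \ref{l:rank}(iii) then gives $\dot\kappa=O(\lambda^4)$.

By \eqref{asym}, we may add to $v$ any element of the kernel of $L$ in $W_{-\delta/2}$. So we can arrange, linearly in $c$, that $v-V$ lies in a fixed closed complement of this kernel. Then $v-V=O(\lambda^4)$ in $W_{-\delta/2}$. The second derivative of $\Phi$ in this direction is
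$$
L\ddot u+\ddot\kappa u_t+2\dot\kappa v_t-2h_yv-f''(v,v),\qquad\text{with }\ddot u\in W_{-\delta}.
$$
Here $\ddot\kappa u_t=L(\beta\kappa u_t)$, where $\beta(t)$ is a primitive of $\ddot\kappa/\kappa^2$ and has at most linear growth. So $\psi$ annihilates the first two terms, \eqref{hess} holds again, and (b) follows.

\smallskip\noindent\emph{Step 3: conclusion.}
By Lemma \ref{l:sard}, for $g$ outside a meagre set we have $L\widetilde W=Y_\delta$ at every zero. Any element of $X$ is the value at $t=0$ of some $\varphi\in W(\R)$ with compact support in time. Choose $v\in\widetilde W$ with $Lv=\mathbf 1_{\{t<0\}}L\varphi$. Then $v(0)\in T^s$ and $(\varphi-v)(0)\in T^u$. Hence $T^u+T^s=X$.
\end{pf}

\section{The blow-up analysis of the Floquet multipliers}\label{sec:blow}

It remains to pass from nondegeneracy to hyperbolicity.

\begin{Proposition}\label{p:hyp}
Let $(p_g,\kappa_g)$, $g\in\cO$, be a branch of nondegenerate periodic orbits. The set of $g\in\cO$ for which $p_g$ is not hyperbolic is nowhere dense.
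\end{Proposition}

Let $Q=\Omega\times(0,1)$, $W=W((0,1))$ and $Y=Y((0,1))$. The monodromy operator $\cM_g:X\to X$ maps $\varphi(0)$ to $\varphi(1)$ for the solutions of $L\varphi=0$. It is compact and depends smoothly on $g$. The number $k(g)$ of its eigenvalues on the unit circle, counted with algebraic multiplicity, is upper semicontinuous.

We argue by contradiction and assume that the relatively closed set $\{k(g)\geq2\}$ has interior points. Passing to a neighborhood of an interior point where $k(g)$ is least, we may assume that
$$
k(g)=k\geq2\quad\text{for all }g\in\cO .
$$
For operators $\cM$ close to a given $\cM_g$, let $\Pi(\cM)$ be the real spectral projection associated with a thin annulus around the unit circle. Let $\Lambda(\cM)=\log|\det(\cM|_{\ran\Pi})|$. Both are smooth functions of $\cM$, and our assumption gives
\begin{equation}\label{Lambda}
\Lambda(\cM_g)=0\quad\text{for all }g\in\cO .
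\end{equation}

Let $\phi_1,\dots,\phi_k$ be solutions of $L\phi=0$ whose initial values form a basis of $\ran\Pi$. Let $\psi_j^1\in\ran\Pi^*$ be the basis dual to $\phi_j(1)$. Then
\begin{equation}\label{dLambda}
d\Lambda(\cM)B=\sum_j\langle\psi_j^1,B\phi_j(0)\rangle .
\end{equation}
We define $\psi_j\in L^{q'}(Q)$ by
\begin{equation}\label{psi}
\iint_Q\psi_j\cdot L\varphi=\langle\psi^1_j,\varphi(1)\rangle
\quad\text{for all }\varphi\in W\text{ with }\varphi(0)=0 .
\end{equation}
The $\psi_j$ are smooth in $Q$ and solve $L^*\psi_j=0$. Taking $\varphi=\beta(t)\phi_i$ shows that $\kappa\int_\Omega\psi_j\cdot\phi_i\,dx=\delta_{ij}$ for a.e. $t$. Hence Proposition \ref{p:profile}(ii) applies to their span.

For a direction $h$, we write $v=\dot p$. Then
\begin{equation}\label{first}
Lv+\dot\kappa p_t=h,\qquad\iint v\cdot\zeta_0=0,
\qquad\dot L\varphi=\dot\kappa\varphi_t-h_y\varphi-f''(v,\varphi).
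\end{equation}
We call a family of smooth functions on $Q$ \emph{$M$-negligible} if it is supported in a fixed compact subset of $Q$ and is $O(\lambda^M)$ in some Sobolev space $H^{-s}$.

\begin{Lemma}\label{l:negl}
Assume that $h(x,p)$ and $h_y(x,p)$ are $M$-negligible. Then $\dot\kappa$, $\|v(0)\|_X$ and $\|\dot\cM\|$ are $O(\lambda^M)$. If $\zeta\in C_c^\infty(Q)$ is fixed and $\varphi$ solves $L\varphi=\zeta$, $\varphi(0)=0$, then $\|\dot\varphi(1)\|_X=O(\lambda^M)$.
\end{Lemma}

\begin{pf}
We first claim that for every $M$-negligible $\rho$ there is an $M$-negligible $\rho^\sharp$ such that $L\rho^\sharp-\rho=O(\lambda^M)$ in $Y$. Let $Lw=\rho$, $w(0)=0$. By duality and interior regularity for $L^*$, we have $w=O(\lambda^M)$ in $H^{-s}_{\rm loc}(Q)$. Take $\rho^\sharp=\eta w$, where $\eta\in C_c^\infty(Q)$ equals $1$ near the support of $\rho$. Since $Lw=0$ near the support of the derivatives of $\eta$, interior estimates give $[L,\eta]w=O(\lambda^M)$ uniformly. This proves the claim.

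Applying \eqref{iso} to $(v-h^\sharp,\dot\kappa)$, we obtain $\dot\kappa=O(\lambda^M)$ and $v-h^\sharp=O(\lambda^M)$ in $W$.

Now let $L\varphi=\zeta$, with $\zeta$ and $\varphi(0)$ independent of $\e$ and $\|\varphi(0)\|_X\leq1$. Then $\varphi$ is bounded in $W$ and in $C^\infty_{\rm loc}(Q)$. By \eqref{first}, $L\dot\varphi=-\dot L\varphi$ is the sum of an $M$-negligible family $\rho$ and a term which is $O(\lambda^M)$ in $Y$, uniformly in $\varphi(0)$. Thus $\dot\varphi-\rho^\sharp=O(\lambda^M)$ in $W$, and $\dot\varphi(1)=O(\lambda^M)$. The case $\zeta=0$ is the bound for $\dot\cM$.
\end{pf}

For an affine map $\ell:\R^N\to\R^m$ and a unit vector $e\in\R^N$, we set
$$
c_j=(\ell\cdot p_t)\,\p_e(\ell\cdot\phi_j)-(\ell\cdot\phi_j)\,\p_e(\ell\cdot p_t).
$$
The second variation of \eqref{Lambda} yields a pointwise identity.

\begin{Lemma}\label{l:identity}
For every $g\in\cO$ and all $\ell$ and $e$, we have $\sum_jc_j\psi_j=0$ in $Q$.
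\end{Lemma}

\begin{pf}
By continuity, it suffices to prove this at a good point $z_0\in Q$ with $p(z_0)\neq p(x_0,0)$, and for $\ell(x_0)$ admissible. For small $O$, the set $U_0\cup U_1$ is then relatively compact in $Q$. Let $a=\eta a_0$, with $\eta\in C_c^\infty(O)$ real and $a_0\in\R^m$, and let
$$
h=a\,(e^{iS}+e^{-iS}).
$$
Since $\vartheta_t\neq0$, integration by parts in $t$ shows that $h$ and $h_y$ are $M$-negligible for every $M$. The same is true of $e^{\pm iS}b$ and $e^{\pm2iS}b$ for any amplitude $b$ bounded by a power of $\lambda^{-1}$. We take $M$ large in Lemmas \ref{l:wkb} and \ref{l:negl}. The symbol $\simeq$ will denote equality in $W$ up to a power of $\lambda$ which is as high as we please.

By \eqref{first} and \eqref{iso},
$$
v\simeq V:=\sum_\pm e^{\pm iS}T_\pm a,\qquad V=O(\lambda^2),\quad\nabla V=O(\lambda).
$$
The right-hand side of the equation
$$
L\ddot p+\ddot\kappa p_t=2h_yv+f''(v,v)-2\dot\kappa v_t
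$$
is therefore bounded in $Y$. So $\ddot p$ is bounded in $W$, and $\ddot\kappa$ is bounded.

In this proof we vary $\phi_j$ by solving the perturbed linearized equation with fixed initial value. Put $w_j=\theta_y\cdot\phi_j$. Up to a high power of $\lambda$ in $Y$,
$$
-\dot L\phi_j=\sum_\pm e^{\pm iS}\big(\pm i\lambda^{-2}w_ja+O(1)\big).
$$
Lemma \ref{l:wkb} gives
$$
\dot\phi_j\simeq\sum_\pm e^{\pm iS}\big(\pm i\lambda^{-2}T_\pm(w_ja)+O(\lambda^2)\big).
$$
In particular $\dot\phi_j=O(1)$, $\nabla\dot\phi_j=O(\lambda^{-1})$ and $f''(v,\dot\phi_j)=O(1)$. Also,
$$
\ddot L\phi_j=\ddot\kappa\,\p_t\phi_j-2h_{yy}(v,\phi_j)-f'''(v,v,\phi_j)-f''(\ddot p,\phi_j)=-2h_{yy}(V,\phi_j)+O(1).
$$

We differentiate \eqref{Lambda} twice. The term $d^2\Lambda(\dot\cM,\dot\cM)$ tends to $0$ by Lemma \ref{l:negl}. Using \eqref{dLambda}, \eqref{psi} and $L\ddot\phi_j=-\ddot L\phi_j-2\dot L\dot\phi_j$, we obtain
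\begin{equation}\label{second}
\sum_j\iint\psi_j\cdot\big(h_y\dot\phi_j+h_{yy}(V,\phi_j)\big)=O(1).
\end{equation}
In this formula,
\begin{align*}
h_y&=\sum_\pm e^{\pm iS}\big(\pm i\lambda^{-2}a\otimes\theta_y+O(1)\big),\\
h_{yy}&=\sum_\pm e^{\pm iS}\big(-\lambda^{-4}a\otimes\theta_y\otimes\theta_y+O(\lambda^{-2})\big).
\end{align*}
The products containing $e^{\pm2iS}$ are negligible. Hence \eqref{second} reduces to
$$
\lambda^{-4}\sum_j\iint(\psi_j\cdot a)\ \theta_y\cdot\sum_\pm\big(T_\pm(w_ja)-w_jT_\pm a\big)=O(1).
$$
The contribution of $U_1$ is $O(1)$. On $U_0$ we have $\sigma=D+i\kappa$, and by \eqref{T} the inner sum equals
$$
2i\lambda^3(\p_ew_j)D(\sigma^{-2}-\bar\sigma^{-2})a+O(\lambda^4)=8\kappa\lambda^3(\p_ew_j)Ba+O(\lambda^4),
$$
where $B=D^2(D^2+\kappa^2)^{-2}$. Multiplying by $\lambda$ and letting $\lambda\to0^+$, we find
$$
\iint_{U_0}\eta^2\,(\theta_y\cdot Ba_0)\sum_j(\p_ew_j)\,\psi_j\cdot a_0=0 .
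$$
Shrinking the support of $\eta$ shows that $(\theta_y\cdot Ba_0)\sum_j(\p_ew_j)\psi_j\cdot a_0=0$ at $z_0$, for all $a_0$. The first factor is a nonzero linear form in $a_0$, so $\sum_j(\p_ew_j)\psi_j=0$ at $z_0$. Finally, $c_j=(\ell\cdot p_t)^2\p_ew_j$ on $U_0$.
\end{pf}

\begin{Lemma}\label{l:nonzero}
Every nonempty open subset of $Q$ contains a point at which $c_j\neq0$ for some $j$, $\ell$ and $e$.
\end{Lemma}

\begin{pf}
Suppose that all the $c_j$ vanish on a box, on which we may assume $p_t\neq0$. At a given point, $\ell$ and $\p_e\ell$ can be prescribed independently. The dependence of $c_j$ on $\p_e\ell$ shows that $\phi_j=\beta_jp_t$ for some scalar function $\beta_j$. Then $c_j=(\ell\cdot p_t)^2\p_e\beta_j$, so $\beta_j$ depends on $t$ only. Since $0=L\phi_j=\kappa\beta_j'p_t$, it is constant. By Corollary \ref{c:uc}, every $\phi_j$ is a constant multiple of $p_t$ in all of $Q$. This contradicts $k\geq2$.
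\end{pf}

We now show by blow-up that the identity of Lemma \ref{l:identity} cannot persist.

\medskip
\begin{pfn}{Proposition \ref{p:hyp}}
Fix $g\in\cO$. Since $p_t(\cdot,0)\not\equiv0$, there is a nonempty open set of points $z_0=(x_0,t_0)$, with $0<t_0<\frac12$, such that $p(x_0,\cdot)$ is injective on $[0,2t_0]$. By Lemma \ref{l:nonzero}, Proposition \ref{p:profile}(ii) and Lemma \ref{l:good}, we can choose a good point $z_0$ in this set, together with $\ell$ and $e$, such that the adjoint solution
$$
\Psi=\sum_jc_j(z_0)\psi_j
$$
is nonzero and has a profile $P$ at $z_0$. Let $d$ be its order in \eqref{profile}.

We keep $z_0,\ell,e$ fixed and vary $g$, now taking $\Pi(\cM_g)\phi_j(0)$ as the initial value of $\phi_j$. By interior regularity, $\Psi$ depends smoothly on $g$ in $C^\infty_{\rm loc}(Q)$. Lemma \ref{l:identity} and Remark \ref{r:smooth} give
\begin{equation}\label{zero}
\dot\Psi(z_0)=0\quad\text{for every smooth direction }h .
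\end{equation}

\smallskip\noindent\emph{Step 1: the perturbation.}
Fix an integer $K$ with $M:=2K-2>d$, and a function $A\in C_c^\infty(\R^N\times(0,\infty);\R^m)$. Let $\theta$ and $O$ be as in Lemma \ref{l:phase}, for any admissible vector. We take $O$ so small that $U_0\cup U_1$ is relatively compact in $Q$ and $U_1\subset\{t>2t_0\}$. Let $\eta\in C_c^\infty(O)$ equal $1$ near $(x_0,p(z_0))$, and set
$$
V(x,t)=\lambda^2(\p_t^KA)\Big(\frac{x-x_0}\lambda,\frac{t-t_0}{\lambda^2}\Big),
\qquad h(x,y)=\eta(x,y)\,(LV)\big(x,\theta(x,y)\big).
$$
For small $\lambda$,
\begin{equation}\label{sheet}
h(x,p)=LV,\qquad h_y(x,p)=\p_t(LV)\otimes\theta_y\qquad\text{for }t<2t_0 .
\end{equation}
In all of $Q$, the functions $h(x,p)$ and $h_y(x,p)$ are finite sums of terms
$$
\lambda^jb\,(\lambda^2\vartheta_t^{-1}\p_t)^K\Big[\tilde A\Big(\frac{x-x_0}\lambda,\frac{\vartheta-t_0}{\lambda^2}\Big)\Big].
$$
Here $j\geq-2$, $b\in C_c^\infty(U_0\cup U_1)$ does not depend on $\lambda$, and $\tilde A$ is a derivative of a component of $A$. So both functions are $M$-negligible, and Lemma \ref{l:negl} applies.

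\smallskip\noindent\emph{Step 2: negligible variations.}
For $0<t<2t_0$ we have $L(v-V)=-\dot\kappa p_t$, and the initial value of $v-V$ is $O(\lambda^M)$. Hence
\begin{equation}\label{vV}
v-V=O(\lambda^M)\quad\text{in }W((0,2t_0))\text{ and in }C^\infty_{\rm loc}(\Omega\times(0,2t_0)).
\end{equation}
The quantities $\phi_j(0)$ and $\psi_j^1$ are smooth functions of $\cM$, so their variations are $O(\lambda^M)$.

The support of $V$ is a compact subset of $\{t>t_0\}$. By \eqref{first} and \eqref{vV}, it follows that $\dot\phi_j=O(\lambda^M)$ in $W((0,t_0))$, and that $v_t$ and $\nabla v_t$ are $O(\lambda^M)$ at $z_0$. Therefore $\dot c_j(z_0)=O(\lambda^M)$. Differentiating \eqref{psi} and using Lemma \ref{l:negl}, we conclude that
\begin{equation}\label{weak}
\iint\dot\Psi\cdot\zeta=O(\lambda^M)\quad\text{for every fixed }\zeta\in C_c^\infty(Q).
\end{equation}

\smallskip\noindent\emph{Step 3: the blow-up limit.}
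Choose a coordinate vector $e_i$ of $\R^m$ with $\theta_y\cdot e_i\neq0$ at $z_0$. We take a local fundamental solution of $L$ with pole $z_0$, apply it to $e_i$, and cut it off. This gives a function $\Gamma$ with compact support in $\Omega\times(0,2t_0)$, smooth away from $z_0$, such that $\Gamma,\nabla\Gamma\in L^1$ and
$$
L\Gamma=e_i\delta_{z_0}+\zeta,\qquad\zeta\in C_c^\infty(Q).
$$
By the parametrix construction \cite[Chapter 9]{Fr},
$$
\lambda^N\Gamma(x_0+\lambda x,t_0+\lambda^2t)\to\gamma(x,t)e_i,
\qquad\gamma=c_*t^{-N/2}\exp\Big(-\frac{\kappa|x|^2}{4d_it}\Big),\quad c_*>0,
$$
in $C^1_{\rm loc}(\{t>0\})$. We test the equation $L^*\dot\Psi=-\dot L^*\Psi$ with $\Gamma$. By \eqref{zero} and \eqref{weak}, the left-hand side gives $O(\lambda^M)$. By \eqref{first}, \eqref{sheet} and \eqref{vV}, we obtain
$$
\iint\Psi\cdot\p_t(LV)\,(\theta_y\cdot\Gamma)+\iint\Psi\cdot f''(V,\Gamma)=O(\lambda^M).
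$$
The support of $V$ has measure $O(\lambda^{N+2})$. On it we have $\Psi=O(\lambda^d)$ and $f''(V,\Gamma)=O(\lambda^{-N})$, so the second integral is $O(\lambda^{d+2})$. We rescale the first integral, divide by $\lambda^d$, and let $\lambda\to0^+$. By \eqref{profile},
$$
\iint\gamma\,P\cdot(\kappa\p_t-D\Delta)\p_t^{K+1}A=0 .
$$
Since $A$ is arbitrary,
\begin{equation}\label{limit}
\p_t^{K+1}(\kappa\p_t+D\Delta)(\gamma P)=0\quad\text{in }\R^N\times(0,\infty).
\end{equation}

Let $R$ be a nonzero $\R^m$-valued polynomial in $x$ whose coefficients are rational in $t$. Then
\begin{align*}
\p_t(\gamma R)&=\gamma\Big(\frac{\kappa|x|^2}{4d_it^2}\,R+R_1\Big),\\
(\kappa\p_t+D\Delta)(\gamma R)&=\gamma\Big(\frac{\kappa^2|x|^2}{4d_i^2t^2}\,(d_i+D)R+R_2\Big),
\end{align*}
where the degrees in $x$ of $R_1$ and $R_2$ do not exceed that of $R$. The matrix $d_i+D$ is invertible, so each of the two operators raises the degree by exactly two. Since $P\neq0$, this contradicts \eqref{limit}.
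\end{pfn}

\begin{pfn}{Theorem \ref{main}}
\emph{Equilibria.} The derivative of $(g,p)\mapsto D\Delta p+f(x,p,\nabla p)\in L^q(\Omega)$ is onto, because its range is closed and contains all smooth functions $h(x)$. By Lemma \ref{l:sard}, for $g$ outside a meagre set all equilibria have invertible linearization.

Suppose that, on a branch of such equilibria, the nonhyperbolic parameters have an interior point. As for \eqref{Lambda}, there is then an open set on which a fixed number $k\geq1$ of eigenvalues stay on the imaginary axis. The derivative of the real part of their sum vanishes in all smooth directions $h$. It is continuous for the uniform norms of $h(x,p)$ and $h_y(x,p)$, so it also vanishes for $h=y-p(x)$. But this direction fixes $p$ and translates the spectrum, so the derivative equals $k$. Hence the nonhyperbolic parameters are nowhere dense.

\smallskip\noindent\emph{Density.}
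Together with Propositions \ref{p:nondeg}, \ref{p:trans} and \ref{p:hyp}, and since countably many branches suffice, this shows that $F+g$ is Kupka--Smale for a residual set of $g\in\cG$. Given a Whitney neighborhood of $0$, we can multiply the $g_i$ by small constants so that the unit ball of $\cG$ is mapped into it. That neighborhood therefore contains a smooth $g$ for which $F+g$ is Kupka--Smale. The same applies with $F+g_0$ in place of $F$, for any smooth $g_0(x,y)$, and such functions are dense in $C^r$.

\smallskip\noindent\emph{The $G_\delta$ property.}
It suffices to show that the nonlinearities which are not Kupka--Smale form an $F_\sigma$ set for locally uniform $C^2$ convergence. This topology is separable and metrizable, and it is coarser than the Whitney topology.

For $n\geq1$, consider the $f$ which have a nonhyperbolic equilibrium bounded by $n$ in $C^1$. Consider also those which have a nonhyperbolic periodic orbit bounded by $n$ in $C^1$, with diameter at least $1/n$ and a period in $[1/n,n]$. Both sets are closed, by parabolic compactness and the upper semicontinuity of the number of eigenvalues on the imaginary axis or on the unit circle.

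A hyperbolic equilibrium or periodic orbit persists on an open set of $f$, with closed local stable and unstable manifolds which vary continuously in the $C^1$ sense \cite{BJR,He1}. The unstable one is compact. Countably many such families contain all hyperbolic equilibria and periodic orbits. Fix two of them and an integer $n$. Consider the $f$ which have a nontransverse orbit going from the local unstable manifold to the local stable one in time $n$, while staying bounded by $n$ in $C^1$. They form a relatively closed subset of an open set, hence an $F_\sigma$. Every $f$ which is not Kupka--Smale belongs to one of the countably many sets just described, and conversely.
\end{pfn}

\begin{pfn}{Corollary \ref{cor}}
The $G_\delta$ property has just been proved. Smooth nonlinearities are dense, so let $F$ be smooth and let $\mathcal U$ be a Whitney neighborhood of $F$. We must cut off in the gradient variable $\xi\in\R^{mN}$, since a function of $(x,y)$ alone does not decay as $|\xi|\to\infty$.

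By the previous proof, the set of nonlinearities which are not Kupka--Smale is a countable union of closed sets $\mathcal B$. We may choose them so that, for each $\mathcal B$, the failure occurs along solutions bounded in $C^1$ by a constant $R=R(\mathcal B)$. Let $\chi\in C_c^\infty(\R^{mN})$ equal $1$ for $|\xi|\leq R+1$. If $g$ is small in the Whitney topology, then $F+\chi(\xi)g\in\mathcal U$. By Theorem \ref{main}, we can choose such a $g$ with $F+g$ Kupka--Smale.

The nonlinearities $F+\chi g$ and $F+g$ agree near every solution bounded by $R$ in $C^1$, and the notions in Definition \ref{def} depend only on the linearization along the solution. Hence $F+\chi g\notin\mathcal B$. So each $\mathcal B$ is nowhere dense, and the conclusion follows because $C^r$ with the Whitney topology is a Baire space.
\end{pfn}

\end{document}
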